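\documentclass[12pt,fleqn,a4paper]{amsart}
\usepackage[in]{fullpage}
\usepackage{amssymb,parskip,enumitem}
\setlist[enumerate,1]{label=\textit{\roman*)}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\CC}{\mathbb C}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}\newcommand{\fc}{\mathfrak c}
\newcommand{\Gv}{G^\vee}\newcommand{\siv}{\sigma^\vee}
\newcommand{\fuv}{\mathfrak u^\vee}\newcommand{\fnv}{\mathfrak n^\vee_X}
\newcommand{\se}{\mathsf e}\newcommand{\sT}{\mathsf T}
\newcommand{\sA}{\mathsf A}\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}\newcommand{\sD}{\mathsf D}
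\newcommand{\sF}{\mathsf F}\newcommand{\sG}{\mathsf G}
\newcommand{\Xq}{\overline X}\newcommand{\GU}{\overline{G/U}}
\newcommand{\<}{\langle}\renewcommand{\>}{\rangle}
\DeclareMathOperator{\Exp}{Exp}\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Rad}{Rad}\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}\newcommand{\IC}{\mathrm{IC}}

\title{The dual group and the IC function of an affine spherical variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be an affine spherical variety, possibly singular, with connected generic Borel stabilizer and a semiinvariant volume form on its open orbit. We compute the IC function of the arc space of $X$ over finite fields of good split reduction. It is given by a Weyl denominator times the unramified $L$-factor of a Borel submodule of an explicit graded representation of the dual group $\Gv_X$. No restriction is placed on $\Gv_X$. For $\Gv_X=\Gv$ this proves, over these fields, a conjecture of Sakellaridis and Wang.
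\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a spherical variety for a connected reductive group $G$. Following Gaitsgory--Nadler \cite{GN} and Sakellaridis--Venkatesh \cite{SV}, Knop and Schalke \cite{KS} attached to $X$ a reductive group $\Gv_X$ with a homomorphism to the Langlands dual group $\Gv$. Knop \cite{Kn} showed that this construction is functorial. A main reason for introducing $\Gv_X$ is the expectation that its representations produce the $L$-functions occurring in the harmonic analysis of $X$.

For affine $X$ this expectation concerns the \emph{IC function} $\Phi_X$, the trace of Frobenius on the intersection complex of the arc space. In order to explain the Rankin--Selberg method, Sakellaridis \cite{Sa1} conjectured that $\Phi_X$ is a generating function for an unramified $L$-factor. This holds for the affine closures of $G/R_uP$ and $G/[P,P]$ by Braverman--Finkelberg--Gaitsgory--Mirkovi\'c \cite{BFGM}, and for toric varieties and $L$-monoids by Bouthier--Ng\^o--Sakellaridis \cite{BNS}. Many affine homogeneous varieties are treated in \cite{Sa2,Sa3}. For smooth $X$, Ben-Zvi, Sakellaridis and Venkatesh \cite{BZSV} gave a recipe for the relevant representation.

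The most far-reaching result for singular $X$ is due to Sakellaridis and Wang \cite{SW}. They assume $\Gv_X=\Gv$ and express $\Phi_X$ in terms of a crystal. They conjecture that the answer comes from a Lagrangian subspace of a symplectic $\Gv$-module (\cite[Conj.~1.1.1]{SW}), and they prove this in the minuscule case.

Here we determine $\Phi_X$ with no assumption on $\Gv_X$ and no minuscule condition.

\begin{theorem}\label{thm:intro}
Let $X$ be an affine spherical variety over $\CC$. Assume that its generic stabilizer in a Borel subgroup is connected and that its open orbit has a semiinvariant volume form. Then there is an explicit finite dimensional graded $\Gv_X$-module $V_X$ with a Borel submodule $V_X^+$ such that the following holds. Over every finite field $\mathbb F_q$ of good split reduction, the values of $\Phi_X$ are, up to explicit powers of $q$, the coefficients of the antidominant weights in
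\[
\prod_{\gamma}(1-e^\gamma)\Big/\prod_{(d,\lambda)}(1-q^{-d/2}e^\lambda).
\]
Here $\gamma$ runs through the positive roots of $\Gv_X$, and $(d,\lambda)$ runs through the degrees and weights of a basis of $V_X^+$.
\end{theorem}

The precise statement is Theorem~\ref{thm:main}. The split case of the conjecture of Sakellaridis and Wang is Corollary~\ref{cor:SW}.

The proof is a uniqueness argument in the manner of Kazhdan and Lusztig, applied to the plethystic logarithm of a series which encodes $\Phi_X$. This logarithm is determined by three properties. First, its coefficients are self-dual up to an explicit term. We get this from Poincar\'e duality on a parabolic version of the compactified Zastava spaces of \cite{SW}. Secondly, the support condition for intersection complexes gives a degree bound at antidominant weights. Finally, there is a functional equation for each spherical root, which we prove using the list of rank one varieties in \cite{Kn}. That the proposed answer obeys the degree bound is a statement about Demazure modules.

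Unlike \cite{SW}, we use neither semismallness, which fails for general $\Gv_X$, nor a description of the fibers of the Zastava spaces.

\section{The dual group and the representation $V_X$}

Let $G$ be a connected reductive group over $\CC$ with Borel subgroup $B$, simple roots $S$ and Weyl group $W$. Let $X$ be a normal affine spherical $G$-variety with open $B$-orbit $X^\circ$ and open $G$-orbit $X^\bullet$. As in \cite{Kn}, $\Xi$ is the weight lattice of $X$, and $\Sigma$ is the set of spherical roots, normalized to be primitive in $\ZZ S$. The stabilizer $P$ of $X^\circ$ corresponds to $S^p\subseteq S$. Throughout we assume:
\begin{itemize}
\item[(A)] $\Xi$ is a direct summand of the character group of $B$. Equivalently, the stabilizers of $B$ on $X^\circ$ are connected.
\item[(B)] There is a non-zero $G$-semiinvariant form $\omega$ of top degree on $X^\bullet$.
\end{itemize}
By (A) we have $\Sigma\subseteq\Xi$. Put $\Gamma:=\Hom(\Xi,\ZZ)$ and $\Gamma^-:=\{\theta\in\Gamma\mid\<\Sigma,\theta\>\le0\}$. The latter is the set of lattice points of the valuation cone.

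Fix a smooth complete toroidal embedding $\Xq$ of $X^\bullet$, and let $\Xq^\circ$ be the complement of the closures of the colors. Then $G\Xq^\circ=\Xq$. The local structure theorem (see \cite[\S29]{Ti}) provides a point $x_0\in X^\circ$ and a Levi decomposition $P=LU$ such that $Lx_0$ is the quotient torus $A$ of $L$ with character group $\Xi$, and such that $\Xq^\circ=U\times\overline A$. Here $\overline A$ is a toric variety whose fan is supported on the valuation cone.

We choose a maximal torus $T\subseteq B\cap L$ and, using (A), a section $A\to T$. Then $B_0:=AU$ acts simply transitively on $X^\circ$. For $\chi\in\Xi$ let $f_\chi$ be the function with $f_\chi(b^{-1}x_0)=\chi(b)$, $b\in B$. Evaluating $\omega$ on a basis of the Lie algebra of $B_0$ gives a multiple of $f_\kappa$ for some $\kappa\in\Xi$. If $2\rho$ and $2\rho_L$ are the sums of the positive roots of $G$ and $L$, then $\kappa-2\rho+2\rho_L$ is a character of $G$.

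Let $\fc\subseteq\Gamma$ be the set of $\lambda$ with $\<\chi,\lambda\>\ge0$ whenever $f_\chi$ is regular. This monoid is strictly convex. Cocharacters of $T$ and their images in $\Gamma$ are denoted by the same letter. The coroots of the roots of $U$ are non-zero elements of $\fc$, and so is the valuation $\nu_D$ of any color $D$.

By (A), the dual group $\Gv_X$ is a subgroup of $\Gv$. Its weight lattice is $\Gamma$, its simple roots are the $\siv$, and its simple coroots are the $\sigma\in\Sigma$. It commutes with the principal $\mathrm{SL}(2)$ of $L^\vee$ (\cite[Prop.~9.10]{KS}, \cite[\S2]{Kn}). Let $\se$ be the corresponding nilpotent element, and grade its centralizer $\mathfrak g^\vee_\se$ by $2+\operatorname{ad}2\rho_L$. If $\fuv$ is the nilradical of the parabolic dual to $P$, then $\fuv_\se:=\fuv\cap\mathfrak g^\vee_\se$ contains the sum $\fnv$ of the positive root spaces of $\Gv_X$.

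The possible spherical roots are listed in Table~\ref{tab} under the names used in \cite{Kn}. There $|\sigma|$ is the support of $\sigma$ and $y_i:=e^{\alpha_i^\vee}$. The last column is explained in Section~\ref{sec:red}.

\begin{table}[ht]
\caption{}\label{tab}
$\begin{array}{lllll}
&\sigma&|\sigma|\setminus S^p&e^{\siv}&u'_\sigma\\\hline
\sA_1&\alpha_1&\alpha_1&y_1&0\\
\sB_{n\ge2}&\alpha_1+\ldots+\alpha_n&\alpha_1&y_1^2&[2n-2]y_1\\
\sG_2&2\alpha_1+\alpha_2&\alpha_1&y_1^2&[4]y_1\\
\sD_2&\alpha_1+\alpha_2&\alpha_1,\alpha_2&y_1=y_2&[1]y_1\\
\sD_{n\ge3}&2\alpha_1+\ldots+2\alpha_{n-2}+\alpha_{n-1}+\alpha_n&\alpha_1&y_1&[2n-3]y_1\\
\sB_3''&\alpha_1+2\alpha_2+3\alpha_3&\alpha_3&y_3&[5]y_3\\\hline
\sA_{n\ge2}&\alpha_1+\ldots+\alpha_n&\alpha_1,\alpha_n&y_1y_n&[n-1](y_1+y_n)\\
\sB'_{n\ge2}&\alpha_1+\ldots+\alpha_n&\alpha_1,\alpha_n&y_1^2y_n&[n-1](y_1+y_1y_n)\\
\sC_{n\ge3}&\alpha_1+2\alpha_2+\ldots+2\alpha_{n-1}+\alpha_n&\alpha_2&y_2^2&([2n-2]+[2n-4])y_2\\
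\sC'_{n\ge3}&\alpha_1+2\alpha_2+\ldots+2\alpha_{n-1}+\alpha_n&\alpha_1,\alpha_2&y_1y_2^2&[2n-3](y_2+y_1y_2)\\
\sF_4&\alpha_1+2\alpha_2+3\alpha_3+2\alpha_4&\alpha_4&y_4^2&([10]+[4])y_4\\
\sG_2'&\alpha_1+\alpha_2&\alpha_1,\alpha_2&y_1y_2^3&[1](y_2+y_1y_2^2)\\\hline
\end{array}$
\end{table}

We need Luna's description of the colors \cite{Lu}. A simple root $\alpha\in\Sigma$ moves two colors, whose valuations add up to $\alpha^\vee$. Any other $\alpha\in S\setminus S^p$ moves one color, and by (A) its valuation is $\alpha^\vee$. Two roots of the second kind move the same color exactly when their sum is a spherical root of type $\sD_2$.

If $\sigma$ is of type $\sA_1$, $\sB_n$ or $\sG_2$, let $\cA(\sigma)$ be the set of colors moved by $\alpha_1$. Otherwise put $\cA(\sigma):=\varnothing$. Let $\cA$ be the union of these sets. For $D\in\cA$ and $\sigma\in\Sigma$ we have
\begin{equation}\label{eq:luna}
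\<\sigma,\nu_D\>=1\text{ if }D\in\cA(\sigma),\qquad\<\sigma,\nu_D\>\le0\text{ otherwise.}
\end{equation}
For colors coming from type $\sA_1$ this is one of Luna's axioms. For the others it holds since $\nu_D$ is half a simple root of $\Gv_X$.

Different colors may have the same valuation. To keep them apart, let $\tilde\Gamma$ be the lattice whose basis consists of $\cA$ and of one symbol $\tilde\sigma$ for each $\sigma$ with $\cA(\sigma)=\varnothing$. Put $\tilde\sigma:=D+D'$ if $\cA(\sigma)=\{D,D'\}$, where $D=D'$ is allowed. Then $D\mapsto\nu_D$, $\tilde\sigma\mapsto\siv$ defines a map $\tilde\Gamma\to\Gamma$. The $\tilde\sigma$ and the pull-backs of the $\sigma$ form a based root datum. So we get a reductive group $\tilde G$ with weight lattice $\tilde\Gamma$ and a homomorphism $\Gv_X\to\tilde G$.

\begin{definition}
Let $C_X$ be the sum of all simple $\tilde G$-modules having an extremal weight in $\cA$, each taken once. Let $C_X^+$ be the $\fnv$-submodule generated by extremal vectors $w_D$ of the weights $D\in\cA$.

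Let $\Theta$ be the finite set of those indecomposable elements of the monoid $(\fc\cap\Gamma^-)+\sum_D\ZZ_{\ge0}\nu_D$ which are not the valuation of a color. The sum is over all colors. For $\theta\in\Gamma^-$ let $V(\theta)$ be the simple $\Gv_X$-module with lowest weight $\theta$. We put
\begin{align*}
S_X&:=C_X\oplus\textstyle\bigoplus_{\theta\in\Theta}(V(\theta)\oplus V(\theta)^*),&V_X&:=\mathfrak g^\vee_\se/\mathfrak g^\vee_X\oplus S_X,\\
S_X^+&:=C_X^+\oplus\textstyle\bigoplus_{\theta\in\Theta}V(\theta),&V_X^+&:=\fuv_\se/\fnv\oplus S_X^+.
\end{align*}
Here $C_X$ has degree $1$, $V(\theta)$ has degree $\<\kappa,\theta\>$, and $V(\theta)^*$ has degree $2-\<\kappa,\theta\>$.
\end{definition}

Let $\Delta:=\prod_{\gamma>0}(1-e^\gamma)$ be the Weyl denominator of $\Gv_X$. The next lemma is proved in the appendix.

\begin{lemma}\label{lem:colors}\
\begin{enumerate}
\item The module $C_X$ has an invariant symplectic form for which $C_X^+$ is Lagrangian.
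\item $\ch C_X^+-\sum_{D\in\cA(\sigma)}e^{\nu_D}$ is invariant under the reflection $s_\sigma$.
\item No weight in $\Gamma^-$ occurs in $\Delta\cdot\ch C_X^+$.
\end{enumerate}
\end{lemma}

Now we pass to finite fields. The geometric objects above, and the finitely many auxiliary varieties and isomorphisms used below, are defined over a finitely generated subring $k_0\subset\CC$. We take $k_0$ so large that their stated properties persist on all fibers. A finite field $k=\mathbb F_q$ with a homomorphism $k_0\to k$ is said to be of \emph{good split reduction}. Such fields exist in every sufficiently large characteristic.

Fix such a field and put $\cO:=k[[t]]$, $F:=k((t))$, $K:=G(\cO)$, $v:=q^{-1/2}$. For $\lambda\in\Gamma$ let $x_\lambda:=t^{-\lambda}x_0$. The $x_\theta$ with $\theta\in\Gamma^-$ represent the $K$-orbits in $X^\bullet(F)$, see Lemma~\ref{lem:cartan}. A function on $X^\bullet(F)$ is called \emph{admissible} if it is $K$-invariant and its support is bounded in $X(F)$. Its \emph{Radon transform} is the formal series
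\[
\Rad f:=\sum_{\lambda\in\Gamma}v^{\<\kappa,\lambda\>}e^\lambda\int_{U(F)}f(ux_\lambda)\,du,\qquad\operatorname{vol}U(\cO)=1.
\]
The integrands have compact support since $Ux_\lambda$ is closed in $X$.

By the theorem of Grinberg--Kazhdan and Drinfeld, the formal neighborhood of an arc $\gamma\in X(\cO)\cap X^\bullet(F)$ is the product of an infinite dimensional formal disc and the completion of a finite type scheme $Y$ at a point $y$. One calls $(Y,y)$ a \emph{formal model}. Following \cite{BNS}, $\Phi_X(\gamma)$ is the trace of Frobenius on the stalk at $y$ of the intersection complex of $Y$, normalized to be generically constant in degree $0$ on each component. We identify $\overline\QQ_\ell$ with $\CC$ and extend $\Phi_X$ by zero to an admissible function.

Finally, put
\[
L(V_X^+):=\prod_{(d,\lambda)}\frac1{1-v^de^\lambda},\qquad
c:=\prod_{\alpha}\frac{1-v^{2-\<2\rho_L,\alpha^\vee\>}e^{\alpha^\vee}}{1-v^{-\<2\rho_L,\alpha^\vee\>}e^{\alpha^\vee}},
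\]
where $(d,\lambda)$ is as in Theorem~\ref{thm:intro} and $\alpha$ runs through the roots of $U$. Both products are expanded in $\CC[[\fc]]$.

\begin{theorem}\label{thm:main}
Let $X$ be an affine spherical variety satisfying \textup{(A)} and \textup{(B)}, and let $k$ be of good split reduction. Then:
\begin{enumerate}
\item For every $\theta\in\Gamma^-$, the number $v^{\<\kappa,\theta\>}\Phi_X(x_\theta)$ is the coefficient of $e^\theta$ in $\Delta\cdot L(V_X^+)$.
\item $\Rad\Phi_X=c\cdot\Delta\cdot L(V_X^+)$.
\end{enumerate}
\end{theorem}

If $\Gv_X=\Gv$ then $L=T$ and $V_X^+=S_X^+$. Together with Lemma~\ref{lem:colors} \textit{i)} this gives the split case of \cite[Conj.~1.1.1]{SW}:

\begin{corollary}\label{cor:SW}
Assume in addition that $\Gv_X=\Gv$. Then $S_X$ is a symplectic $\Gv$-module, $S_X^+$ is a Lagrangian subspace with weights in $\fc$, and
\[
\Rad\Phi_X=\prod_{\alpha>0}(1-q^{-1}e^{\alpha^\vee})\cdot L(S_X^+).
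\]
\end{corollary}

\begin{remarks}
\textit{i)} The definition of $V_X$ follows the recipes of \cite{SW} for $\Gv_X=\Gv$ and of \cite[\S4]{BZSV} for smooth $X$. Conditions (A) and (B) are also part of the setting of \cite[Conj.~1.1.1]{SW}.

\textit{ii)} The module $C_X$ can be far from minuscule. Let $G_0$ be adjoint, and let $N_0$ be the kernel of a generic additive character of its maximal unipotent subgroup. Let $X$ be the affine closure of $(G_0\times\mathbf G_m)/H$ with $H=\{(\rho^\vee(a)n,a)\mid a\in\mathbf G_m,\ n\in N_0\}$. One color is moved by all simple roots. So $C_X$ contains the $G_0^\vee$-module with highest weight $\rho^\vee$.

\textit{iii)} We do not treat non-split forms or small characteristics. Nor do we address the finer conjecture of \cite{SW} that their crystal is isomorphic to the crystal basis of a representation.
\end{remarks}

\section{Asymptotic series}

In this section we recast the Iwahori argument of Casselman and Shalika, as used in \cite{Sa2,Sa3}, and the asymptotics of \cite[\S5]{SV} in the form we need.

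Let $I\subseteq K$ be the preimage of $B(k)$. For $x\in X^\circ(F)$ define $\lambda(x)\in\Gamma$ by $\<\chi,\lambda(x)\>=\val f_\chi(x)$. Thus $\lambda(x_\lambda)=\lambda$. Let $\chi_1,\ldots,\chi_r$ generate the monoid of highest weights of $\CC[X]$. The simple modules $V_i\ni f_{\chi_i}$ generate $\CC[X]$. So $X\subseteq\bigoplus V_i^*$, and we write $x=(x^i)$.

\begin{lemma}\label{lem:cartan}\
\begin{enumerate}
\item Every $x\in X^\bullet(F)$ lies in $Kx_\theta$ for a unique $\theta=\theta(x)\in\Gamma^-$.
\item $\val x^i=\<\chi_i,\theta(x)\>$. In particular, $x\in X(\cO)$ if and only if $\theta(x)\in\fc$.
\item For $x\in X^\circ(F)$ we have $\lambda(x)=\theta(x)+\sum_Dn_D\nu_D$ with integers $n_D\ge0$. Moreover, $\{x\mid\lambda(x)=\theta(x)=\theta\}=B_0(\cO)x_\theta=Ix_\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard $x$ as an arc in $\Xq$. Put $\theta(x):=\sum_En_E\nu_E$, where $E$ runs through the boundary divisors and $n_E$ is the intersection number of $x$ with $E$. This function is $K$-invariant. The divisor of $f_\chi$ gives the formula for $\lambda(x)$, and all $n_D$ vanish if and only if $x\in\Xq^\circ(\cO)=U(\cO)\times\overline A(\cO)$. This set is $I$-stable, which proves \textit{iii)}. Finitely many translates of $\Xq^\circ$, defined over $k_0$, cover $\Xq$. This proves \textit{i)}. Both sides of \textit{ii)} are $K$-invariant. They agree at $x_\theta$ since $\phi/f_{\chi_i}$ is regular on $\Xq^\circ$ for all $\phi\in V_i$.
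\end{proof}

Every $\zeta\in\Gamma^-$ is an invariant valuation and filters $\CC[X]$. The spectrum $X_\zeta$ of the associated graded ring is a normal affine spherical subvariety of $\bigoplus V_i^*$. It has the same highest weights and the same $S^p$ as $X$, and its spherical roots are those $\sigma\in\Sigma$ with $\<\sigma,\zeta\>=0$ (see \cite{Po} and \cite[\S\S2.4, 2.5]{SV}). Its open $B$-orbit contains the point
\begin{equation}\label{eq:limit}
x_0':=\lim_{s\to0}\big(s^{-\<\chi_i,\zeta\>}\zeta(s)^{-1}x_0^i\big)_i.
\end{equation}
In the degenerating family, the open $B$-orbits form a constant family $B_0\times\mathbb A^1$. On it the constant form $\omega$ is semiinvariant under the Lie algebra of $G$ for $s\ne0$, hence also for $s=0$. So $X_\zeta$ satisfies (B) with the same $\kappa$. For strictly antidominant $\zeta$ we get the horospherical variety $X_\varnothing$.

Let $\cH$ be the convolution algebra of compactly supported $I$-biinvariant measures on $G(F)$, and let $\epsilon_K$ be the Haar probability measure on $K$. For an antidominant cocharacter $\mu$ of $T$ let $\sT_\mu\in\cH$ be the probability measure on $It^{-\mu}I$. We use the following results of Bernstein (see \cite{HKP}). The map $\mu\mapsto\sT_\mu$ extends to a homomorphism from all cocharacters to $\cH^\times$. The $\sT_\mu$ span an algebra $\mathcal T$ which contains the center $\mathcal Z$ of $\cH$ and is finite over it. Moreover, $\epsilon_K\cH=\epsilon_K\mathcal T$ and $\epsilon_K\cH\epsilon_K=\epsilon_K\mathcal Z$.

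For $\theta\in\Gamma^-$ let $\xi_\theta$ be the invariant probability measure on $Ix_\theta=B_0(\cO)x_\theta$. If $\mu$ is antidominant then $t^{-\mu}B_0(\cO)t^\mu\subseteq B_0(\cO)$, and therefore $\sT_\mu\xi_\theta=\xi_{\theta+\mu}$. Since $\sT_\mu$ is invertible, the family $(\xi_\theta)$ extends uniquely to a family of compactly supported measures $\xi_\lambda$, $\lambda\in\Gamma$, with
\[
\sT_\mu\xi_\lambda=\xi_{\lambda+\mu}\quad\text{for all }\lambda,\mu.
\]

\begin{definition}
The \emph{asymptotic series} of an admissible function $f$ is
\[
\hat f:=\sum_{\lambda\in\Gamma}v^{\<\kappa,\lambda\>}\xi_\lambda(f)\,e^\lambda.
\]
\end{definition}

For $\theta\in\Gamma^-$, the coefficient of $e^\theta$ in $\hat f$ is $v^{\<\kappa,\theta\>}f(x_\theta)$.

\begin{lemma}\label{lem:support}
If the support of $\xi_\lambda$ meets $Kx_\theta$, then $\lambda\in\theta+\fc$, and $\theta$ lies in a finite set which depends on $\lambda$ but not on $k$. In particular, $\hat f$ is supported on a translate of $\fc$, and on $\fc$ itself if $f$ is supported on $X(\cO)$.
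\end{lemma}

\begin{proof}
Write $\xi_\lambda=\sT_\mu^{-1}\xi_{\lambda+\mu}$ with $\mu$ antidominant and $\lambda+\mu\in\Gamma^-$. A point $x$ of the support has the form $gy$, where $y\in Ix_{\lambda+\mu}$ and $g$ lies in the Bruhat closure of $Kt^\mu K$. The denominators of $g^{\pm1}$ on each $V_i$ are bounded in terms of $\mu$. By Lemma~\ref{lem:cartan} \textit{ii)} this bounds $\theta(x)$. More precisely, $gV_i(\cO)\subseteq t^{\<\chi_i,\mu\>}V_i(\cO)$. Hence
\[
\<\chi_i,\lambda+\mu\>=\val f_{\chi_i}(y)=\val(gf_{\chi_i})(x)\ge\<\chi_i,\mu\>+\<\chi_i,\theta(x)\>.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:radon}
$\Rad f=c\hat f$ for every admissible $f$.
\end{lemma}

\begin{proof}
The groups $U_\mu:=t^\mu U(\cO)t^{-\mu}$ exhaust $U(F)$ as $\mu$ becomes very antidominant. If $\lambda+\mu\in\Gamma^-$ then
\[
\int_{U_\mu}f(ux_\lambda)\,du=\operatorname{vol}(U_\mu)\int f(t^\mu x)\,d\xi_{\lambda+\mu}(x)=\sum_{\nu\in\Gamma}c_\mu(\nu)\,\xi_{\lambda-\nu}(f).
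\]
The second equality comes from $\epsilon_K\cH=\epsilon_K\mathcal T$. So the numbers $c_\mu(\nu)$ are independent of $f$ and $\lambda$, and they are the same for $X$ and $X_\varnothing$. For $X_\varnothing$ we have $\Gamma^-=\Gamma$. Thus $c_\mu(\nu)$ is the volume of the set of $u\in U_\mu$ with $ux_0\in Kx_{-\nu}$ in $X_\varnothing$. These volumes increase to a limit $c(\nu)$, and the Gindikin--Karpelevich formula for $U$ says $\sum_\nu c(\nu)v^{\<\kappa,\nu\>}e^\nu=c$. In particular, all $c_\mu$ are supported on $\fc$. By Lemma~\ref{lem:support} the sum over $\nu$ is then finite, uniformly in $\mu$, and we can pass to the limit.
\end{proof}

Therefore both parts of Theorem~\ref{thm:main} follow from the identity $\hat\Phi_X=\Delta\cdot L(V_X^+)$.

\section{Duality}\label{sec:duality}

We treat all finite extensions $k_n$ of $k$ at once. Let $R$ be the integral group ring of the group of $q$-Weil numbers of integral weight, with an invertible variable $\tau$ adjoined. A mixed Frobenius module $M$ has a class $[M]\in R$, and we regard $v$ as the class of $q^{-1/2}$. A Weil number of weight $-d$ has \emph{$v$-degree} $d$, and $\tau$ has $v$-degree $0$. An element of $R$ is determined by its images under the maps $\tr_n:R\to\CC[\tau^{\pm1}]$ which raise Weil numbers to the $n$-th power.

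Let $\psi_n$ be the endomorphism of $R[[\fc]]$ which raises Weil numbers, $\tau$ and all $e^\lambda$ to the $n$-th power. For a series $m$ without constant term put $\Exp m:=\exp\sum_n\psi_n(m)/n$. Thus $\Exp x=(1-x)^{-1}$ for a monomial $x$. The inverse of $\Exp$ is denoted by $\Log$. Let $m\mapsto\overline m$ invert the Weil numbers and fix $\tau$ and $e^\lambda$. We put
\[
m^\dagger:=v^2\overline m
\]
and call $m$ \emph{self-dual} if $m^\dagger=m$. The $v$-degrees of a self-dual element are symmetric about $1$.

Put $u:=\sum_\alpha v^{\<2\rho_L,\alpha^\vee\>}e^{\alpha^\vee}$, summed over the roots of $U$. Decomposing $\fuv$ under $\mathrm{SL}(2)$ writes $u$ as a sum of terms $[l]e^\lambda$, where $[l]:=v^{1-l}+v^{3-l}+\ldots+v^{l-1}$. Replacing each $[l]$ by $v^{l+1}$ gives the graded character $u_\se$ of $\fuv_\se$. Since $[l]+v^{l+1}=v[l+1]$, we have:
\begin{equation}\label{eq:u}
u+u_\se\text{ is self-dual, and }c=\Exp((1-v^2)u).
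\end{equation}

The components of a formal model may have different dimensions, so we refine the IC function. Let $Z$ be an affine variety with a volume form $\omega$ on a smooth open subset $Z^\bullet$, and let $\gamma\in Z(\cO)\cap Z^\bullet(F)$. The tangent space of the arc space at $\gamma$ is the lattice $T_\gamma=\Hom(\gamma^*\Omega_Z,\cO)$. Let $\delta(\gamma)$ be the valuation of $\omega$ on a basis of $T_\gamma$. For a scheme $Y$ let $\IC_d$ be the intersection complex of the union of its $d$-dimensional components, generically in degree $0$. Using a formal model $(Y,y)$ we put
\[
\Psi_Z(\gamma):=\sum_d(v\tau)^{d-\dim T_yY-\delta(\gamma)}[\IC_{d,y}]\in R.
\]
Any two formal models become \'etale locally isomorphic after multiplication by affine spaces (\cite[proof of Prop.~1.2]{BNS}). Hence $\Psi_Z$ is well defined. It is multiplicative in $Z$, and it is $H(\cO)$-invariant if $H$ is a group for which $\omega$ is semiinvariant. Setting $\tau=v^{-1}$ and applying $\tr_1$ gives back $\Phi_Z$.

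Now let a connected linear group $H$ act on $Z$ with an open orbit $Z^\circ\cong H$, such that $\omega$ is semiinvariant. Let $j$ be the function obtained by evaluating $\omega$ on a basis of the Lie algebra $\mathfrak h$. The \emph{Zastava space} $Y(Z,H)$ classifies maps $\PP^1\to[Z/H]$ which generically land in the open point. In our cases it is a scheme locally of finite type. By Beauville--Laszlo gluing, a point $y\in Y(Z,H)(k)$ is the same as a family of classes
\[
\gamma_p\in H(\cO_p)\backslash(Z(\cO_p)\cap Z^\circ(F_p)),
\]
indexed by the closed points $p\in\PP^1$ and almost all trivial. The number $n(y):=\sum_p\deg p\cdot\val j(\gamma_p)$ is the degree of a line bundle, hence locally constant. As in \cite{BNS,SW}, these spaces provide formal models.

\begin{lemma}\label{lem:euler}
The Frobenius trace of $\sum_d(v\tau)^{d-n(y)}[\IC_{d,y}]$ is the product of the traces of the $\Psi_Z(\gamma_p)$. Here the factor at $p$ is formed over $k(p)$, with $\tau^{\deg p}$ in place of $\tau$.
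\end{lemma}

\begin{proof}
Consider the finitely many $p$ where $\gamma_p$ is non-trivial. Away from them, a deformation of $y$ over an Artin ring stays in the open point. So a deformation of $y$, with trivializations of the $H$-torsor on the formal discs at these points, is the same as a deformation of the arcs $\gamma_p$. As $H$ is smooth, the trivializations exist and form an infinite dimensional formal disc. Hence $(Y(Z,H),y)$ is a formal model for the product of the Weil restrictions of the arc spaces at the $\gamma_p$. Its tangent space is $\bigoplus_pT_{\gamma_p}/\mathfrak h(\cO_p)\gamma_p$, which has dimension $n(y)-\sum_p\deg p\cdot\delta(\gamma_p)$. Now apply the K\"unneth formula.
\end{proof}

A central extension of $G$ by a torus changes none of our statements. So we may assume for the rest of this section that $[G,G]$ is simply connected. Let $\GU:=\Spec k[G]^U$, with its right action of $L$. The complement of $G/U$ has codimension at least $2$. We use three Zastava spaces.

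\emph{The space $Y(\GU,U^-\times L)$.} This is the Zastava space of \cite[\S2]{BFGM}. It is isomorphic, locally in the smooth topology, to Drinfeld's compactification $\widetilde{\mathrm{Bun}}_P$, in which $\mathrm{Bun}_P$ is dense (\cite[\S3 and Thm.~1.3]{BFGM}). Hence all components through $y$ have dimension $n(y)$, and $\Psi_{\GU}$ does not involve $\tau$. By \cite[Thm.~1.12]{BFGM}, the restriction of $\Phi_{\GU}$ to $L(F)$, after multiplication by $v^{\val(2\rho-2\rho_L)}$, has Satake transform $\sum_iv^{2i}\ch\operatorname{Sym}^i\fuv$. Summing over $L(\cO)\backslash L(F)$ evaluates a Satake transform at $v^{2\rho_L}$. With $|g|:=-\lambda(gx_0)$ we get
\begin{equation}\label{eq:BFGM}
\sum_{g\in L(\cO)\backslash L(F)}\Phi_{\GU}(g)\,v^{\<\kappa,|g|\>}e^{|g|}=\Exp(v^2u).
\end{equation}

\emph{The space $\tilde Y:=Y(X\times\GU,G\times A)$.} Here $G$ acts diagonally and $A$ acts on $\GU$ from the right. The orbit $Z^\circ=\{(x,gU)\mid g^{-1}x\in X^\circ\}$ is free. The functions $\tilde f_\chi(x,gU):=f_\chi(g^{-1}x)$ are semiinvariant, and $j$ is $\tilde f_\kappa$ times a unit, as one sees by restricting to $g=1$. The degree of the $A$-torsor splits $\tilde Y$ into parts $\tilde Y^\lambda$, $\lambda\in\fc$, on which the divisor of $\tilde f_\chi$ has degree $\<\chi,\lambda\>$. So $n(y)=\<\kappa,\lambda\>$ on $\tilde Y^\lambda$.

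We claim that $\tilde Y^\lambda$ is projective. Put $\chi_0:=\sum\chi_i$. Since $Z^\circ$ is affine, its complement has pure codimension $1$. So it is the zero set of $\tilde f_{\chi_0}$, because this is true on $X\times G/U$. Therefore a point of $\tilde Y^\lambda$ consists of an effective divisor $E$ of degree $\<\chi_0,\lambda\>$ and a $G\times A$-torsor trivialized off $E$. These are subject to two closed conditions: the section given by the base point $(x_0,U)$ extends to $\PP^1$, and $\tilde f_{\chi_0}$ has divisor $E$. Since $k[G\times A]=k[X\times\GU][\tilde f_{\chi_0}^{-1}]$, the poles of the trivialization and of its inverse are bounded by a fixed multiple of $E$. So $\tilde Y^\lambda$ is a bounded closed subscheme of the Beilinson--Drinfeld Grassmannian of the reductive group $G\times A$. This proves the claim.

\emph{The space $Y:=Y(X,B_0)$.} Because of $[X/B_0]=[(X\times G/U)/(G\times A)]$ it is open in $\tilde Y$. Let $Y^\lambda:=Y\cap\tilde Y^\lambda$, and let $Y_0^\lambda\subseteq Y^\lambda$ be the closed subset where $E$ is supported at $0$. Its $k$-points are $U(\cO)\backslash U(F)x_\lambda$. By Lemma~\ref{lem:euler}, the series
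\[
\Rad\Psi:=\sum_{\lambda,d}v^d\tau^{d-\<\kappa,\lambda\>}[H_c^*(Y_0^\lambda,\IC_d)]\,e^\lambda\in R[[\fc]]
\]
specializes under $\tr_n$ to the Radon transform of $\Psi_X$ over $k_n$. Put $\hat\Psi:=c^{-1}\Rad\Psi$. By Lemma~\ref{lem:radon} it specializes to the asymptotic series. Its constant term is $1$.

\begin{theorem}\label{thm:duality}
The series $\Log\hat\Psi-u_\se$ is self-dual.
\end{theorem}

\begin{proof}
First we sum $v^{\<\kappa,\lambda\>}e^\lambda\Psi_{X\times\GU}$ over the classes $\gamma_0$ at the point $0$. By the Iwasawa decomposition, these are represented exactly once by the pairs $(u'gx_\lambda,gU)$ with $\lambda\in\Gamma$, $g\in L(\cO)\backslash L(F)$ and $u'\in U(\cO)\backslash U(F)$, as far as these pairs are integral. Since $gx_\lambda\in A(\cO)x_{\lambda-|g|}$, equations \eqref{eq:BFGM} and \eqref{eq:u} show that the sum is the trace of
\[
\Omega:=\Rad\Psi\cdot\Exp(v^2u)=\hat\Psi\cdot\Exp u.
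\]
Next we sum over all of $\tilde Y(k_n)$. By Lemma~\ref{lem:euler} the result is the Euler product $\prod_p\tr_n\psi_{\deg p}\Omega$ over the closed points of $\PP^1_{k_n}$. Its logarithm is $\sum_N\frac1N(1+q^{nN})\tr_n\psi_N\Log\Omega$. So the trace formula gives
\[
\sum_{\lambda,d}v^d\tau^{d-\<\kappa,\lambda\>}[H^*(\tilde Y^\lambda,\IC_d)]\,e^\lambda=\Exp\big((1+v^{-2})\Log\Omega\big).
\]
Since $\tilde Y^\lambda$ is projective, the left hand side is fixed by $m\mapsto\overline m$ by Poincar\'e duality. Hence so is $(1+v^{-2})\Log\Omega$. As $1+v^{-2}$ is not a zero divisor, $\Log\Omega=\Log\hat\Psi+u$ is self-dual. Now use \eqref{eq:u}.
\end{proof}

For $0\ne\theta\in\fc\cap\Gamma^-$ let $y_\theta\in Y_0^\theta$ be the point given by $x_\theta$. Let $\Theta'$ be the set of those $\theta$ for which $Y^\theta$ has dimension $1$ at $y_\theta$.

\begin{lemma}\label{lem:bound}
Let $0\ne\theta\in\fc\cap\Gamma^-$. If $\theta\in\Theta'$, the coefficient of $e^\theta$ in $\hat\Psi$ is $v\tau^{1-\<\kappa,\theta\>}$. Otherwise all its terms have $v$-degree at least $2$.
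\end{lemma}

\begin{proof}
The coefficient is $v^{\<\kappa,\theta\>}\Psi_X(x_\theta)=\sum_dv^d\tau^{d-\<\kappa,\theta\>}[\IC_{d,y_\theta}]$. The group $\mathrm{PGL}(2)$ acts on $Y^\theta$ through $\PP^1$, and the orbit of $y_\theta$ has positive dimension. If $\theta\in\Theta'$ then, near $y_\theta$, the reduced scheme of $Y^\theta$ is this orbit, hence a smooth curve. Otherwise all components through $y_\theta$ have dimension $d\ge2$, since each of them contains the orbit. The support condition then places $\IC_{d,y_\theta}$ in degrees at most $d-2$. By purity its weights are at most $d-2$.
\end{proof}

\section{Reduction to one spherical root}\label{sec:red}

Let $\sigma\in\Sigma$, and let $P'=MU'$ be the standard parabolic with simple roots $S^p\cup|\sigma|$. The coroots of $U'$ span a representation of $M^\vee$. This group contains both the principal $\mathrm{SL}(2)$ of $L^\vee$ and the rank one subgroup of $\Gv_X$ belonging to $\sigma$. So the contribution of $U'$ to $u$ is $s_\sigma$-invariant. Listing the positive coroots with support in $|\sigma|$, one finds that, modulo $s_\sigma$-invariants,
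\[
u\equiv e^{\siv}+u'_\sigma
\]
with $u'_\sigma$ as in Table~\ref{tab}. For example, in type $\sC_n$ the relevant Levi subgroup of $\mathrm{SO}(2n+1)$ is $\mathrm{GL}(2)\times\mathrm{SO}(2n-3)$, and its nilradical gives $[2][2n-3]y_2+y_2^2$. Invariant terms are dropped in three cases only: the multiples of $y_n$ in type $\sB'_n$, the term $y_1$ in type $\sC'_n$, and $y_1+y_1^2y_2^3$ in type $\sG'_2$.

Let $u_\sigma$ be obtained from $u'_\sigma$ by replacing $[l]$ with $v^{l+1}$. Then
\begin{equation}\label{eq:cross}
u_\se\equiv v^2e^{\siv}+u_\sigma.
\end{equation}
We define the polynomial
\[
Q_\sigma:=\Exp\Big(-u_\sigma-v\sum_{D\in\cA(\sigma)}e^{\nu_D}\Big).
\]

\begin{theorem}\label{thm:FE}
For every admissible $f$, the series $Q_\sigma\hat f/(1-e^{\siv})$ is $s_\sigma$-invariant.
\end{theorem}

Invariance is meant coefficientwise. Functional equations of this kind are due to Sakellaridis \cite{Sa2}, who works over $p$-adic fields and uses the $B$-orbits in $X$. We give a different proof, which yields the form needed here for all types.

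An $s_\sigma$-invariant series in $R[[\fc]]$ is supported on $\fc\cap s_\sigma\fc$. So if its constant term is $1$, its $\Log$ is $s_\sigma$-invariant as well.

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Theorem~\ref{thm:FE}]
Consider the series
\[
m:=u_\se-(1+v^2)\ch\fnv+v\ch C_X^++v\sum_{\theta\in\Theta'}\tau^{1-\<\kappa,\theta\>}\ch V(\theta).
\]
It is supported on $\fc\setminus0$. We claim that $E:=\Log\hat\Psi-m$ vanishes.

By Theorem~\ref{thm:duality}, $E$ is self-dual. Modulo $s_\sigma$-invariants, both $\Log\hat\Psi$ and $m$ equal $-e^{\siv}-\Log Q_\sigma$. For the first this is Theorem~\ref{thm:FE}, applied over all $k_n$ and to each power of $\tau$. For the second it follows from \eqref{eq:cross} and Lemma~\ref{lem:colors} \textit{ii)}. So $E$ is invariant under all $s_\sigma$.

Suppose $E\ne0$, and choose $\theta$ in its support with $\<\chi_0,\theta\>$ minimal. Since $\chi_0$ is positive on $\fc\setminus0$, which contains the $\siv$, we have $\theta\in\Gamma^-$. By minimality, $E_\theta$ is also the coefficient of $e^\theta$ in $\hat\Psi-\Exp m$. Up to terms of $v$-degree at least $2$, the series $\Exp m$ equals
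\[
\Delta\cdot\Big(1+v\ch C_X^++v\sum_{\theta'\in\Theta'}\tau^{1-\<\kappa,\theta'\>}\ch V(\theta')\Big).
\]
By Weyl's character formula and Lemma~\ref{lem:colors} \textit{iii)}, the coefficient of $e^\theta$ in this expression is $v\tau^{1-\<\kappa,\theta\>}$ if $\theta\in\Theta'$, and $0$ otherwise. So Lemma~\ref{lem:bound} shows that all terms of $E_\theta$ have $v$-degree at least $2$. Being self-dual, $E_\theta$ vanishes. This contradiction proves the claim.

Setting $\tau=v^{-1}$ we obtain $\hat\Phi_X=\Delta\cdot L(V_X^+)$, but with $\Theta'$ in place of $\Theta$. It remains to compare these two sets.

\emph{The inclusion $\Theta\subseteq\Theta'$:} Let $\theta\in\Theta$. A geometric point of $Y^\theta$ gives a decomposition $\theta=\sum_p\lambda(\gamma_p)$. By Lemma~\ref{lem:cartan} \textit{iii)} and the definition of $\Theta$, only one $\gamma_p$ is non-trivial, and it is the class of $x_\theta$. So $Y^\theta$ is a curve.

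\emph{The inclusion $\Theta'\subseteq\Theta$:} Put $w^\lambda:=v^{\<\kappa,\lambda\>}e^\lambda$, so that $\Phi_X(x_\theta)$ is the coefficient of $w^\theta$ in $\Delta\cdot L(V_X^+)$. A basis vector of $V_X^+$ of degree $d$ and weight $\lambda$ contributes the factor $(1-q^nw^\lambda)^{-1}$ with $2n=\<\kappa,\lambda\>-d$. We determine the vectors with $n=0$.

For a coroot $\beta$ we have $\<\kappa,\beta\>=2\hgt\beta-\<2\rho_L,\beta\>$. Hence for a vector in $\fuv_\se$ the number $n+1$ is the height of the lowest vector in its $\mathrm{SL}(2)$-string. So $n\ge0$, with equality once for each $\alpha\in S\setminus S^p$. The same formula shows that $\<\kappa,\siv\>$ is even and at least $2$, with equality exactly in types $\sA_1$ and $\sD_2$. Thus the vectors with $n=0$ in $\fuv_\se/\fnv$ correspond to the colors which are not moved by a root in $S\cap\Sigma$. For each remaining color we have $\<\kappa,\nu_D\>=1$. Indeed, $j$ vanishes along every color, and the orders along the two colors moved by $\alpha\in S\cap\Sigma$ add up to $2$. For all other $D\in\cA$ the number $\<\kappa,\nu_D\>$ is odd and at least $3$.

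Altogether, $n$ is always a non-negative integer. It vanishes for one vector of weight $\nu_D$ for each color $D$, for the lowest weight vectors of the $V(\theta)$, and for no others. Moreover, $\Delta\equiv1$ modulo $q$. So $\Phi_X(x_\theta)$ is a polynomial in $q$, and its constant term is the number of ways to write $\theta$ as a sum of colors and elements of $\Theta'$. If $\theta\in\Theta'$, this polynomial is $1$ by Lemma~\ref{lem:bound}. If $\theta$ were not in $\Theta$, it would be a sum of colors and elements of $\Theta\subseteq\Theta'$, and this would be a second way.
\end{proof}

It remains to prove Theorem~\ref{thm:FE}.

\begin{lemma}\label{lem:reduction}
It suffices to prove Theorem~\ref{thm:FE} when $\Sigma=\{\sigma\}$ and $f$ has compact support in $X^\bullet(F)$.
\end{lemma}

\begin{proof}
Put $g:=Q_\sigma\hat f$. The assertion is equivalent to $s_\sigma g=-e^{-\siv}g$. Indeed, the support of $g$ is bounded below on each line $\lambda+\ZZ\siv$, so this identity makes $g$ a polynomial divisible by $1-e^{\siv}$ on each line. Comparing coefficients, we see that the identity for all compactly supported $f$ is a family of finite linear relations
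\begin{equation}\label{eq:rel}
\textstyle\sum_\lambda a_\lambda\,\epsilon_K\xi_\lambda=0,
\end{equation}
whose coefficients depend only on $Q_\sigma$ and $\kappa$. These relations give the identity for all admissible $f$.

Choose $\zeta\in\Gamma^-$ such that $\sigma$ is the only spherical root vanishing on it, and put $X':=X_\zeta$. Then $X$ and $X'$ have the same $Q_\sigma$. This needs comment only in type $\sA_1$. There the two colors are pulled back from $\Spec\CC[X]^{U'}$. On this ring the filtration comes from a grading by the center of $M$, so the degeneration does not change it.

Assume that \eqref{eq:rel} holds on $X'$. On $X$ put $r_n:=\sum_\lambda a_\lambda\epsilon_K\xi_{\lambda+n\zeta}$. By \eqref{eq:limit} and Lemma~\ref{lem:cartan} \textit{ii)} we have
\[
\theta(hx_{n\zeta})=\theta(hx_0')+n\zeta\quad\text{for }n\gg0,
\]
uniformly for $h$ in a compact subset of $G(F)$. The measures $\xi_{\lambda+n\zeta}$ on $X$ and $\xi_\lambda$ on $X'$ are the images of $\sT_\lambda$ under $h\mapsto hx_{n\zeta}$ and $h\mapsto hx_0'$. Hence $r_n=0$ for $n\gg0$. Since $\sT_\zeta^{-1}$ is integral over $\mathcal Z$, there is an $N$ with $r_n\in\mathcal Zr_{n+1}+\ldots+\mathcal Zr_{n+N}$ for all $n$. Descending induction gives $r_0=0$.
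\end{proof}

\section{The case of one spherical root}

Now let $\Sigma=\{\sigma\}$ and $s:=s_\sigma$. We call $\<\sigma,\lambda\>$ the \emph{$\sigma$-degree} of $e^\lambda$ and let $\Gamma_0\subseteq\Gamma$ be the kernel of $\sigma$. The subtorus $A_0\subseteq A$ with cocharacter group $\Gamma_0$ acts on $X$ by $G$-automorphisms, scaling the $V_i$.

For $\theta\in\Gamma^-$ let $\phi_\theta$ be the asymptotic series of $v^{-\<\kappa,\theta\>}1_{Kx_\theta}$. It is $e^\theta$ plus terms of positive $\sigma$-degree. Let $\mathcal M$ be the span of the $\phi_\theta$. An element of $\mathcal M$ is determined by its part of $\sigma$-degree $\le0$, and this part is a finite sum.

\begin{lemma}\label{lem:shape}\
\begin{enumerate}
\item $\mathcal M=\CC[\Gamma]^s\phi_0$.
\item Assume that $\sigma$ takes the value $1$ on $\Gamma$. Then $(1-a+b)\phi_0=1-e^{\siv}$, where $b$ is a multiple of $e^{\siv}$ and $a$ is the part of $\phi_0$ of $\sigma$-degree $1$. The support of $a$ lies in a finite set independent of $k$.
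\end{enumerate}
\end{lemma}

\begin{proof}
Put $z^\lambda:=v^{-\<\kappa,\lambda\>}e^\lambda$, and normalize $|\omega|$ so that $X^\circ(\cO)$ has volume $1$. The orbit $B_0(\cO)x$ then has volume $v^{2\<\kappa,\lambda(x)\>}$. Therefore
\begin{equation}\label{eq:zeta}
\Rad f=\int_{X^\circ(F)}z^{\lambda(x)}f(x)\,|\omega|.
\end{equation}
Define a linear map $J:\CC[\Gamma]\to\mathcal M$ by $J(z^\lambda):=\hat f$, where $f|\omega|=\epsilon_K\xi_\lambda$. For $\theta\in\Gamma^-$, the series $J(e^\theta)$ is a positive multiple of $\phi_\theta$. So $J$ is surjective. We claim that $J$ is $\CC[\Gamma]^s$-linear.

The action of $A_0(F)$ shifts $\lambda(x)$ and $\theta(x)$ by the same element of $\Gamma_0$. By Lemma~\ref{lem:cartan} \textit{iii)} it shifts the $\xi_\lambda$ accordingly. So $J$ is $\CC[\Gamma_0]$-linear, by \eqref{eq:zeta} and Lemma~\ref{lem:radon}.

Next let $h\in\epsilon_K\cH\epsilon_K$. By the Iwasawa decomposition, convolving $f|\omega|$ with $h$ multiplies \eqref{eq:zeta} by an element $h_X\in\CC[\Gamma]$. If $A^\vee$ is the maximal torus of $\Gv_X$, then $h_X$ is the restriction of the Satake transform of $h$ to $\eta A^\vee\subseteq T^\vee$, where $\eta:=v^{2\rho-\kappa}$. On the other hand $h\in\epsilon_K\mathcal T$. Hence there is $h'_X\in\CC[\Gamma]$ with $J(h'_Xp)=h_XJ(p)$ for all $p$. Both elements are the same for $X$ and $X_\varnothing$. For $X_\varnothing$ all of $A$ acts by automorphisms, so there $J$ is $\CC[\Gamma]$-linear. Thus $h'_X=h_X$.

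So $J$ is linear over the algebra generated by $\CC[\Gamma_0]$ and the $h_X$. Its target lies in an integral domain containing $\CC[\Gamma]$. It therefore suffices to show that the fraction field of this algebra contains $\CC[\Gamma]^s$. This means that the generic fibers of the corresponding morphism on $A^\vee$ lie in $s$-orbits.

Let $\chi\in A^\vee$ be generic, and let $\chi'$ agree with $\chi$ on $\Gamma_0$ and satisfy $\eta\chi'=w(\eta\chi)$ with $w\in W$. Then $w$ stabilizes $\eta A^\vee$. So $w$ stabilizes $\Xi_\QQ$, and $w\rho_L-\rho_L\in\Xi_\QQ$. Both $\rho_L$ and $w\rho_L$ are orthogonal to $\Xi$ for a $W$-invariant scalar product. Hence they are equal, and $\chi'=w\chi$. It follows that $w$ fixes $\Gamma_0$ pointwise. Being orthogonal, it acts on $\Gamma$ as $1$ or $s$. This proves the claim.

In particular, $\mathcal M$ is a $\CC[\Gamma]^s$-module. If $\<\sigma,\theta\>=0$ then $e^\theta\phi_0=\phi_\theta$. If $\<\sigma,\theta\><0$ then $(e^\theta+e^{s\theta})\phi_0-\phi_\theta$ is a combination of $\phi_{\theta'}$ with $\<\sigma,\theta'\>>\<\sigma,\theta\>$. Induction gives \textit{i)}.

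For \textit{ii)} choose $\nu$ with $\<\sigma,\nu\>=-1$, so that $s\nu=\nu+\siv$. For $n\ge0$ the series $g_n:=e^{-n\nu}J(e^{n\nu})$ is a positive constant $\beta_n$ plus terms of $\sigma$-degree $>n$. The identity $e^{2\nu}=(e^\nu+e^{s\nu})e^\nu-e^{\nu+s\nu}$ shows that $g_{n+1}-e^{\siv}g_n$ is independent of $n$. Letting $n$ grow we get
\[
g_1-e^{\siv}g_0=\beta_1(1-e^{\siv}).
\]
Now $g_0=\beta_0\phi_0$. Comparing parts of $\sigma$-degree $\le0$ gives $\phi_\nu=(e^\nu+e^{s\nu}-ae^\nu)\phi_0$, that is, $g_1=\beta_1(1+e^{\siv}-a)\phi_0$. So the formula holds with $b=(1-\beta_0/\beta_1)e^{\siv}$. Finally, for $\zeta\in\Gamma_0$ the coefficient of $e^{s\nu-\zeta}$ in $\phi_0$ is that of $e^{s\nu}$ in $\phi_\zeta$. By Lemma~\ref{lem:support} it vanishes for $\zeta$ outside a fixed finite set.
\end{proof}

By part \textit{i)}, Theorem~\ref{thm:FE} is now reduced to the identity
\begin{equation}\label{eq:goal}
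Q_\sigma\phi_0=1-e^{\siv}.
\end{equation}

\emph{The upper half of Table~\ref{tab}:} The variety $X^\bullet$ is induced, through the parabolic opposite to $P'$, from the open orbit $X_M^\bullet$ of the $M$-variety $X_M:=\Spec\CC[X]^{U'}$ (\cite[\S3.4]{Lu}). The latter has the same $\Xi$, $\Sigma$, $S^p$ and $\kappa$. For antidominant $\mu$, the transpose of $\sT_\mu$ sends an $I$-invariant function $f$ to $x\mapsto\int f(t^{-\mu}nx)\,dn$, where $n$ runs through the negative unipotent part of $I$. The group opposite to $U'$ acts trivially on $X_M^\bullet$. So restriction to $X_M^\bullet(F)$ commutes with these operators, hence with their inverses. Thus $X$ and $X_M$ have the same $\phi_0$, and we may assume $G=M$.

Then $X_1:=X^\bullet/A_0$ has rank $1$ and its weight lattice contains $\sigma$. By Akhiezer's classification (\cite{Ak}, see \cite[Table~3]{Kn}) it is a split affine quadric or, in odd dimension, possibly its quotient by $\pm1$. The colors are the components of the zero set of an isotropic linear form. They are smooth and disjoint. So \eqref{eq:zeta} gives
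\[
c\,\phi_0=1+\sum_D\varrho_D\frac{q^{-1}z^{\nu_D}}{1-q^{-1}z^{\nu_D}},\qquad\varrho_D:=(q-1)\frac{\#D(k)}{\#X_1^\circ(k)},
\]
where the points of $D$ are counted in $X_1$.

In type $\sA_1$ there are two colors $D,D'$, both with $\varrho=1$ and $\<\kappa,\nu\>=1$. This gives $c\,\phi_0=(1-v^2e^{\siv})/((1-ve^{\nu_D})(1-ve^{\nu_{D'}}))$, which is \eqref{eq:goal}.

In the other types there is one color. Write $u'_\sigma=[l]y$, so that $y=e^{\nu_D}$. Then $\dim X_1=l+2$, $\<\kappa,\nu_D\>=l+1$, and
\[
c=\frac{1-v^2e^{\siv}}{1-e^{\siv}}\cdot\frac{1-v^{l+1}y}{1-v^{1-l}y}.
\]
We have $\#X_1^\circ(k)=(q-1)q^{l+1}$, while $\#D(k)$ is $q$ times the number of points of the split affine quadric of dimension $l$. This number is $q^l+q^{l/2}$ for even $l$ and $q^l-q^{(l-1)/2}$ for odd $l$. Hence $\varrho_D=1+v^l$ or $\varrho_D=1-v^{l+1}$, and
\[
c\,\phi_0=\frac{1+vy}{1-v^{1-l}y}\quad(l\text{ even}),\qquad c\,\phi_0=\frac{1-v^2y}{1-v^{1-l}y}\quad(l\text{ odd}).
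\]
Since $e^{\siv}=y^2$ in the first case and $e^{\siv}=y$ in the second, both give \eqref{eq:goal}.

\emph{The lower half of Table~\ref{tab}:} Here $u_\sigma=\mu_1+\mu_2$ is a sum of two monomials of $\sigma$-degree $1$ and of $v$-degrees $d_1,d_2\ge2$. Moreover, $Q_\sigma=(1-\mu_1)(1-\mu_2)$. We show that duality alone forces \eqref{eq:goal}.

The coefficients of $c\,\phi_0$ count, up to powers of $v$, the points of open subsets of the $Y_0^\lambda$. So $\phi_0$ lifts to $R[[\fc]]$, and Lemma~\ref{lem:shape} \textit{ii)} holds with $a,b\in R[\Gamma]$. Put $m:=-\Log(1-a+b)$ and let $m_i$ be its part of $\sigma$-degree $i\ge1$.

By Lemmas \ref{lem:shape} \textit{i)} and \ref{lem:support}, the series $\hat\Psi/\phi_0$ is $s$-invariant. Together with \eqref{eq:cross} this gives
\[
\Log\hat\Psi-u_\se\equiv m-u_\sigma-(1+v^2)e^{\siv}
\]
modulo $s$-invariants. By Theorem~\ref{thm:duality}, the series $(m-u_\sigma)-(m-u_\sigma)^\dagger$ is therefore $s$-invariant. All its terms have positive $\sigma$-degree, so it vanishes. Since $m_1=a$, we obtain:
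\begin{equation}\label{eq:sd}
a-u_\sigma\text{ and all }m_i\text{ with }i\ge2\text{ are self-dual.}
\end{equation}

The next step is modeled on Estermann's treatment of Euler products \cite{Es}. Write formally $a=x+y$ and $b=xy$, and put $p_i:=x^i+y^i\in\ZZ[a,b]$. With the M\"obius function $\mu$ we have $im_i=\sum_{d\mid i}\mu(d)\psi_d(p_{i/d})$. Let $\Pi$ be a finitely generated group of monomials which is stable under the bar involution and contains $v$ and the monomials of $a$ and $b$. For a unitary character $\pi$ of $\Pi$ let $r(\pi)$ be the larger absolute value of the roots of $\mathsf x^2-\pi(a)\mathsf x+\pi(b)$. Let $r$ be the maximum of $r(\pi)$.

Suppose $r>1$. Choose $\pi$ with $r(\pi)>\sqrt r$ and $\pi(v^2)\notin\mathbb R$. Then \eqref{eq:sd} gives
\[
\pi(p_i)-\pi(v^2)\pi(\overline{p_i})=O(i\,r^{i/2}).
\]
The left hand side is a linear combination of $i$-th powers. A root of absolute value $r(\pi)$ occurs in it with coefficient $n-\pi(v^2)n'$ for some integers $n\ge1$ and $n'\ge0$. This coefficient is not zero, which contradicts the estimate. So $r\le1$. In particular, by Parseval's identity, $b$ is zero or a monomial up to sign.

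Now specialize each monomial of $v$-degree $d$ and $\sigma$-degree $i$ to $v^d\mathsf t^i$, where $v$ and $\mathsf t$ are variables. Because of $r\le1$, the image of $1-a+b$ has Mahler measure $1$. By Boyd's version of Kronecker's theorem \cite{Bo} it is, up to a unit, a product of cyclotomic polynomials in monomials. By \eqref{eq:sd}, the image of $a-a^\dagger$ is $v^{d_1}+v^{d_2}-v^{2-d_1}-v^{2-d_2}$ times $\mathsf t$. So the image of $a$ is neither zero nor a monomial up to sign, and there must be two factors linear in $\mathsf t$. Moreover, the $i$-th factor is either $1-v^{d_i}\mathsf t$ or $1+v^{2-d_i}\mathsf t$. The image of $m_2$ is the sum of $v^{4-2d_i}\mathsf t^2$ over the factors of the second kind. It is self-dual, so there are no such factors. Hence $b$ is a monomial of $v$-degree $d_1+d_2$.

It follows that for every $\pi$ both roots have absolute value $1$. Thus $\pi(a)$ is $\pi(b)$ times its complex conjugate. So the smallest and the largest $v$-degree occurring in $a$ add up to $d_1+d_2$. Suppose that the self-dual element $a-u_\sigma$ is non-zero, with extreme $v$-degrees $1-i$ and $1+i$, where $i\ge0$. Then that sum is at most $1-i+\max(1+i,d_1,d_2)<d_1+d_2$. This is impossible, so $a=\mu_1+\mu_2$.

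Finally, $m_2=\mu_1\mu_2-b$ is self-dual and homogeneous of $v$-degree at least $4$. So it vanishes, and $1-a+b=Q_\sigma$. This proves \eqref{eq:goal}, and with it Theorems \ref{thm:FE} and \ref{thm:main}.\qed

\section{Appendix: The module generated by the colors}

We prove Lemma~\ref{lem:colors}. It suffices to do so with weights in $\tilde\Gamma$, since an element of $\tilde\Gamma$ is antidominant exactly when its image in $\Gamma$ is. Let $E_\sigma,F_\sigma$ be Chevalley generators for $\tilde G$. Let $\ell:\tilde\Gamma\to\ZZ$ be the linear form with $\ell(D)=1$ for all $D\in\cA$ and $\ell(\tilde\sigma)=2$ for all $\sigma$.

1. For $D\in\cA(\sigma)$ we have $s_\sigma D=-D'$ with $D'\in\cA(\sigma)$. So $C_X$ is isomorphic to its dual and contains extremal vectors $w_{-D}$. Let $C_X^-$ be generated by them under the $F_\sigma$. By \eqref{eq:luna}, each $F_\sigma w_D$ is zero or a multiple of some $w_{-D'}$, and each $E_\sigma w_{-D}$ is zero or a multiple of some $w_{D'}$. Hence $C_X^++\sum_D\CC w_{-D}$ is a Borel submodule which contains $F_\sigma C_X^+$. The same holds with the signs reversed. So $C_X^++C_X^-$ is a submodule, and therefore equal to $C_X$. The form $\ell$ is odd and positive on the weights of $C_X^+$, and odd and negative on those of $C_X^-$. The parts with $\ell=\pm1$ are spanned by the $w_{\pm D}$.

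2. Let $2\rho_X$ be the sum of the positive coroots of $\tilde G$. Then $\ell-2\rho_X$ vanishes on the roots. So it is constant on the weights of a simple summand of $C_X$, and it is zero if that summand is isomorphic to its dual. On such a summand $2\rho_X$ has odd eigenvalues, so its invariant form is alternating. The other summands occur in dual pairs. Thus $C_X$ has a $\tilde G$-invariant symplectic form. The subspaces $C_X^\pm$ are isotropic because of the sign of $\ell$. This proves \textit{i)}.

3. The weights of $C_X$ on a line $\lambda+\ZZ\tilde\sigma$ form an unbroken string. Suppose that $\ell$ changes sign on it. Then it contains weights $D$ and $-D'$ with $D+D'=\tilde\sigma$, so $D\in\cA(\sigma)$. The weight space of $D$ is spanned by $w_D$, which is killed by $E_\sigma$. So the string is $\{D,-D'\}$. Every other string belongs entirely to $C_X^+$ or to $C_X^-$. This proves \textit{ii)}.

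4. Let $V$ be a simple summand of $C_X$ with highest weight $\lambda$. Then $V\cap C_X^+$ is a sum of Demazure submodules, and it is proper since $V$ contains some $w_{-D}$. The Demazure submodules of $V$ are spanned by subsets of one basis, and the intersection of two of them is a sum of Demazure submodules (\cite{Ka,Li}). By inclusion and exclusion, $\ch(V\cap C_X^+)$ is an integral combination of characters of proper Demazure submodules $V_w\subset V$.

5. It remains to show that no antidominant weight $\theta$ occurs in $\Delta\ch V_w$. This is a known orthogonality property of Demazure characters (compare \cite{vdK}), and we recall the argument. Let $(f,g)$ be the constant term of $fg\Delta$. The Demazure operators $\partial_\sigma f:=(s_\sigma f-e^{\tilde\sigma}f)/(1-e^{\tilde\sigma})$ are self-adjoint for this pairing, since $\Delta/(1-e^{\tilde\sigma})$ is $s_\sigma$-invariant. By Demazure's character formula, the coefficient in question is
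\[
(\partial_we^\lambda,e^{-\theta})=(e^\lambda,\partial_{w^{-1}}e^{-\theta}).
\]
Suppose that it is not zero. The left hand side shows that $\theta$ is a weight of $V_w$ plus a sum of positive roots. Since $V_w$ is proper, this gives $\theta>w_0\lambda$. In the same way, the right hand side gives $-\lambda\ge-w_0\theta$, that is, $\theta\le w_0\lambda$. This contradiction proves \textit{iii)}.\qed

\begin{thebibliography}{BFGM}

\bibitem[Ak]{Ak} D. Akhiezer, \emph{Equivariant completions of homogeneous algebraic varieties by homogeneous divisors}, Ann. Global Anal. Geom. \textbf{1} (1983).

\bibitem[BZSV]{BZSV} D. Ben-Zvi, Y. Sakellaridis, A. Venkatesh, \emph{Relative Langlands duality}, arXiv:2409.04677.

\bibitem[BNS]{BNS} A. Bouthier, B. C. Ng\^o, Y. Sakellaridis, \emph{On the formal arc space of a reductive monoid}, Amer. J. Math. \textbf{138} (2016).

\bibitem[Bo]{Bo} D. Boyd, \emph{Kronecker's theorem and Lehmer's problem for polynomials in several variables}, J. Number Theory \textbf{13} (1981).

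\bibitem[BFGM]{BFGM} A. Braverman, M. Finkelberg, D. Gaitsgory, I. Mirkovi\'c, \emph{Intersection cohomology of Drinfeld's compactifications}, Selecta Math. \textbf{8} (2002).

\bibitem[Es]{Es} T. Estermann, \emph{On certain functions represented by Dirichlet series}, Proc. London Math. Soc. \textbf{27} (1928).

\bibitem[GN]{GN} D. Gaitsgory, D. Nadler, \emph{Spherical varieties and Langlands duality}, Mosc. Math. J. \textbf{10} (2010).

\bibitem[HKP]{HKP} T. Haines, R. Kottwitz, A. Prasad, \emph{Iwahori--Hecke algebras}, J. Ramanujan Math. Soc. \textbf{25} (2010).

\bibitem[Ka]{Ka} M. Kashiwara, \emph{The crystal base and Littelmann's refined Demazure character formula}, Duke Math. J. \textbf{71} (1993).

\bibitem[Kn]{Kn} F. Knop, \emph{Functoriality properties of the dual group}, Doc. Math. \textbf{24} (2019).

\bibitem[KS]{KS} F. Knop, B. Schalke, \emph{The dual group of a spherical variety}, Trans. Moscow Math. Soc. \textbf{78} (2017).

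\bibitem[Li]{Li} P. Littelmann, \emph{A Littlewood--Richardson rule for symmetrizable Kac--Moody algebras}, Invent. Math. \textbf{116} (1994).

\bibitem[Lu]{Lu} D. Luna, \emph{Vari\'et\'es sph\'eriques de type A}, Publ. Math. IH\'ES \textbf{94} (2001).

\bibitem[Po]{Po} V. Popov, \emph{Contractions of actions of reductive algebraic groups}, Mat. Sb. \textbf{130} (1986).

\bibitem[Sa1]{Sa1} Y. Sakellaridis, \emph{Spherical varieties and integral representations of $L$-functions}, Algebra Number Theory \textbf{6} (2012).

\bibitem[Sa2]{Sa2} Y. Sakellaridis, \emph{Spherical functions on spherical varieties}, Amer. J. Math. \textbf{135} (2013).

\bibitem[Sa3]{Sa3} Y. Sakellaridis, \emph{Inverse Satake transforms}, in: Geometric aspects of the trace formula, Springer, 2018.

\bibitem[SV]{SV} Y. Sakellaridis, A. Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque \textbf{396} (2017).

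\bibitem[SW]{SW} Y. Sakellaridis, J. Wang, \emph{Intersection complexes and unramified $L$-factors}, J. Amer. Math. Soc. \textbf{35} (2022).

\bibitem[Ti]{Ti} D. Timashev, \emph{Homogeneous spaces and equivariant embeddings}, Springer, 2011.

\bibitem[vdK]{vdK} W. van der Kallen, \emph{Longest weight vectors and excellent filtrations}, Math. Z. \textbf{201} (1989).

\end{thebibliography}

\end{document}
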